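\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Mo}{\mathcal M}
\newcommand{\Fo}{\mathcal F}
\newcommand{\Ho}{\mathcal H}
\newcommand{\rmd}{\mathrm d}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Injectivity sets for the spherical Radon transform in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Photoacoustic tomography requires recovering a function from its averages over spheres centred on a detector surface. Agranovsky and Quinto conjectured in 1996 that, for compactly supported functions, uniqueness can fail only if the centres lie on a translated zero set of a homogeneous harmonic polynomial, up to a set of codimension two. They proved this in the plane. We prove the conjecture in $\R^3$, without any assumption on the centres or on the shape of the support. In particular, an arbitrarily small surface with one point of nonzero Gaussian curvature determines every compactly supported function.

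\bigskip\noindent
\textbf{Keywords.} Spherical means, injectivity sets, harmonic cones, Fourier slice identity, photoacoustic tomography.

\bigskip\noindent
\textbf{AMS subject classifications.} 44A12, 35L05, 35A18, 14P25.
\end{abstract}

\section{Introduction}

Let $f\colon\R^3\to\R$ be continuous with compact support, and let $\Sigma\subset\R^3$. We ask whether $f$ is determined by the averages
\begin{equation}
(\Mo f)(x,r):=\frac1{4\pi}\int_{S^2}f(x+r\omega)\,\rmd\omega
\end{equation}
with $x\in\Sigma$ and $r>0$. The function $\Mo f$ is the spherical Radon transform of $f$, and $\Sigma$ is an \emph{injectivity set} if the answer is yes for every $f$. By linearity, the problem is to describe the sets
\[
N(f):=\{x\in\R^3:(\Mo f)(x,r)=0\text{ for all }r>0\},\qquad f\ne0 .
\]
These are also the sets on which a wave with initial velocity $f$ and zero initial displacement stays at rest.

The question arises in photoacoustic tomography \cite{KK} and in a problem of Lin and Pinkus on approximation by radial functions (see \cite{AQ96}). A \emph{harmonic cone} is a set $a+h^{-1}(0)$ with $h\neq0$ a homogeneous harmonic polynomial. Agranovsky and Quinto \cite{AQ96} conjectured that in every dimension $N(f)$ lies in the union of a harmonic cone and an algebraic set of codimension at least two, and proved this in $\R^2$. In higher dimensions, closed surfaces are injectivity sets \cite{ABK}, and so are cones that lie in no harmonic cone \cite{AVZ}. The conjecture is known for distributions with finite support and for supports consisting of disjoint balls \cite{AQ01}. Geometric restrictions on $N(f)$, including a ruled structure for convex supports, were found in \cite{AK}. The closest result to ours is that of Agranovsky \cite{Agr}: a real-analytically ruled surface in $\R^3$ without parallel rulings that lies in $N(f)$ is a union of cones, whose vertices may differ. Here we prove the conjecture in $\R^3$ (Theorem~\ref{thm:cone}), with the help of a Fourier slice identity for centres near a line (Theorem~\ref{thm:slice}).

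\subsection{Statement of the main results}

The \emph{circumcentre} of a compact set is the centre of the smallest closed ball containing it. Given a line in $\R^3$, we use cylindrical coordinates $(s,\xi)$, where $s$ runs along the line and $\xi=re^{i\theta}\in\R^2=\C$. We write $f^{[n]}(s,r)$ for the $n$-th Fourier coefficient of $f$ in $\theta$. The Fourier transform in $s$ followed by the Hankel transform of order $n$ in $r$ is
\[
(\Ho_n\Fo f^{[n]})(\kappa,\mu):=\int_0^\infty\!\!\int_\R e^{-i\kappa s}J_n(\mu r)f^{[n]}(s,r)\,\rmd s\,r\,\rmd r .
\]

\subsubsection*{The cone theorem}

\begin{theorem}[The Agranovsky--Quinto conjecture in $\R^3$]\label{thm:cone}
Let $f\in C_c(\R^3)$ be nonzero, and let $a$ be the circumcentre of $\supp f$. Then
\[
N(f)=\bigl(a+P^{-1}(0)\bigr)\cup V,
\]
where $V$ is an algebraic set of dimension at most one, and $P$ is a homogeneous polynomial, possibly constant, that divides a nonzero homogeneous harmonic polynomial.
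\end{theorem}

\begin{proof}
See Sections~\ref{sec:lines}--\ref{sec:end}.
\end{proof}

The theorem extends to compactly supported distributions. Convolution with a radial bump function changes neither $N(f)$ nor, by the theorem of supports, the circumcentre. For detector surfaces we obtain the following criterion.

\begin{corollary}[Injectivity for surfaces]
Let $\Sigma\subset\R^3$ be a nonempty $C^2$ surface, which may be arbitrarily small.
\begin{enumerate}
\item[(a)] $\Sigma$ is an injectivity set if and only if it lies in no harmonic cone.
\item[(b)] If the Gaussian curvature of $\Sigma$ is nonzero at some point, then $\Sigma$ is an injectivity set.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\Sigma\subset N(f)$ with $f\neq 0$, then $\Sigma\subset a+P^{-1}(0)$, because $\Sigma\setminus V$ is dense in $\Sigma$. Conversely, by the Funk--Hecke formula, $N(f)$ contains $a+h^{-1}(0)$ for $f(x)=\chi(|x-a|)h(x-a)$. This proves (a). A surface inside an algebraic cone coincides with the cone near a dense set of its points, so its Gaussian curvature vanishes. This proves (b).
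\end{proof}

\subsubsection*{A Fourier slice identity}

For $\lambda>0$ put
\begin{equation}\label{eq:v}
v_\lambda(x):=\frac{4\pi}\lambda\int_0^\infty\sin(\lambda r)(\Mo f)(x,r)\,r\,\rmd r
=\int_{\R^3}\frac{\sin(\lambda|x-y|)}{\lambda|x-y|}f(y)\,\rmd y .
\end{equation}
These functions are real-analytic and vanish on $N(f)$.

\begin{theorem}[Fourier slice identity along a line]\label{thm:slice}
For every line, every $f\in C_c(\R^3)$, every integer $n\ge0$ and every $\lambda>0$,
\begin{equation}\label{eq:slice}
v_\lambda^{[n]}(s,r)=\frac\pi\lambda\int_{-\lambda}^{\lambda}e^{i\kappa s}J_n(\mu r)\,(\Ho_n\Fo f^{[n]})(\kappa,\mu)\,\rmd\kappa,
\qquad \mu=\sqrt{\lambda^2-\kappa^2}.
\end{equation}
\end{theorem}

\begin{proof}
See Section~\ref{sec:slice}.
\end{proof}

This identity is elementary, and it resembles one of Haltmeier \cite{Hal}. There, a Fourier transform along the vertex plane turns integrals over cones into slices of a Fourier--Hankel transform of $f$, and inversion formulas follow. We use the slices instead to constrain the unknown set $N(f)$ near the lines that it contains. Such lines are the degenerate case in our geometric argument.

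\subsection{Outline}

Section~\ref{sec:proofs} contains the proofs. The two-dimensional part of $N(f)$ is the zero set of a polynomial $P=P_m+\dots+P_d$, expanded into homogeneous terms at the circumcentre. We must show $m=d$. In Sections~\ref{sec:slice}--\ref{sec:pos} we prove that otherwise $P_{m+1}/P_m$ is positive on a set $E\subset S^2$ whose convex hull contains the origin. In Sections~\ref{sec:sphere}--\ref{sec:end} we show that this is impossible. The nonlinear factors of $P_m$ are handled by counting zeros on a great circle, and the linear ones by averaging over a reflection group. Section~\ref{sec:disc} discusses what remains open.

\section{Proofs of the main results}\label{sec:proofs}

Fix $f\ne0$ and put $K=\supp f$. A \emph{harmonic divisor} is a real polynomial that divides a nonzero harmonic polynomial. For $z\in\C^3$ we write $z^2=z_1^2+z_2^2+z_3^2$. We begin with a reduction that goes back to Lin and Pinkus (see \cite{AQ96}).

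\begin{lemma}[Reduction to a polynomial]\label{lem:P}
There are a square-free harmonic divisor $P$ and an algebraic set $V$ of dimension at most one with $N(f)=P^{-1}(0)\cup V$. Moreover,
\begin{equation}\label{eq:gauss}
\int e^{\sigma(y-z)^2}f(y)\,\rmd y=0\qquad\text{for }\sigma\in\C,\ z\in\C^3,\ P(z)=0 .
\end{equation}
\end{lemma}

\begin{proof}
By the Weierstrass theorem, $N(f)$ is the common zero set of the polynomials $\Pi_j=|\cdot|^{2j}*f$, $j\ge0$. They do not all vanish. Since $\Delta\Pi_j=2j(2j+1)\Pi_{j-1}$, the first nonzero one is harmonic. Let $P$ be the product of their distinct common real irreducible factors. Let $V$ be the common zero set of the $\Pi_j$ after division by their greatest common divisor. Expanding the exponential gives \eqref{eq:gauss}.
\end{proof}

We move the circumcentre to $0$ and write $P=P_m+\dots+P_d$ with $P_m,P_d\ne0$. The real and complex zero sets of $P$ are denoted by $S$ and $S_\C$. A homogeneous divisor of a harmonic polynomial divides each of its homogeneous terms. So Theorem~\ref{thm:cone} follows once we show $m=d$.

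The \emph{tangent cone} of a polynomial at a point is its lowest nonzero Taylor term. Its \emph{leading form} along a line is its part $p(s,\xi)$ of lowest degree $k$ in $\xi$, and $k$ is its \emph{order} along the line. Harmonic divisors have the following two properties.
\begin{enumerate}
\item[(D1)] If $q$ is a harmonic divisor, so is every nonzero limit of rescalings $c_jq(x_j+r_j\,\cdot)$, and in particular every tangent cone of $q$. To see this, normalize the rescaled cofactors and pass to a subsequence.
\item[(D2)] For all but finitely many $s$, the leading form of a harmonic divisor along a line is a constant times a product of distinct real linear forms in $\xi$. Indeed, it divides the leading form of a harmonic polynomial, which has the form $\im(c(s)\xi^n)$.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:slice} (the Fourier slice identity)}\label{sec:slice}

By \eqref{eq:v}, $v_\lambda(x)=\frac1{4\pi}\int_{S^2}e^{i\lambda x\cdot\omega}\hat f(\lambda\omega)\,\rmd\omega$. Write $\lambda\omega=(\kappa,\mu e^{i\phi})$, so that $\rmd\omega=\lambda^{-1}\rmd\kappa\,\rmd\phi$. Then
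\[
v_\lambda(s,re^{i\theta})=\frac1{4\pi\lambda}\int_{-\lambda}^\lambda e^{i\kappa s}\int_0^{2\pi}e^{i\mu r\cos(\theta-\phi)}\hat f(\kappa,\mu e^{i\phi})\,\rmd\phi\,\rmd\kappa .
\]
Bessel's identity $\int_0^{2\pi}e^{it\cos\phi-in\phi}\rmd\phi=2\pi i^nJ_n(t)$ shows that the $n$-th Fourier coefficient of $\hat f$ in $\phi$ is $2\pi(-i)^n\Ho_n\Fo f^{[n]}$. Applying it once more, to the convolution in $\phi$, gives \eqref{eq:slice}.

\subsection{Leading forms along lines}\label{sec:lines}

The slice identity restricts how sheets of $S$ can twist about a common line.

\begin{lemma}[Splitting]\label{lem:split}
The leading form of $P$ along any line can be written as
\[
p(s,\xi)=\beta(s)\prod_{i=1}^k\alpha_i(s)\cdot\xi ,
\]
where $\beta$ is a real polynomial and each $\alpha_i$ is a pair of coprime real polynomials.
\end{lemma}

\begin{proof}
By Gauss's lemma it suffices to split $p$ over $\R(s)$, and we may assume $k\ge2$. Apply (D2) and the implicit function theorem to $r^{-k}P$. Over some interval of $s$, the set $S$ then contains $k$ analytic sheets $\theta=\theta_j(s)+O(r)$, with the $\theta_j$ distinct modulo $\pi$.

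Let $n\ge0$ be the least index with $f^{[n]}\ne0$. Inserting the power series of the Bessel functions in \eqref{eq:slice} gives
\begin{equation}\label{eq:exp}
v_\lambda=\im\Bigl[\Bigl(c-\frac{r^2(c''+\lambda^2c)}{4n+4}\Bigr)\xi^n+c_1\xi^{n+1}+c_2\xi^{n+2}\Bigr]+O(r^{n+3}),
\end{equation}
where $c,c_1,c_2$ depend on $s$ and $\lambda$, and primes denote $\partial_s$. By \eqref{eq:slice}, $c$ is the Fourier integral of a bounded function supported in $[-\lambda,\lambda]$. It is nonzero for arbitrarily small $\lambda$, because $\Ho_n\Fo f^{[n]}$ is analytic and nonzero. Hence \emph{the analytic functions $c(\cdot,\lambda)$ are not all proportional on any interval}. Also $n\ge1$, since $v_\lambda$ vanishes on the line.

We restrict \eqref{eq:exp} to the sheets, on which it vanishes. The terms of order $r^n$ show that the differences $\theta_j-\theta_1$ are constant multiples of $\pi/n$, and that $c=We^{-in\theta_1}$ with $W$ real. Put $\tilde c_l=c_le^{in\theta_1}$. The terms of order $r^{n+1}$ show that each $\im(\tilde c_1e^{i\theta_j})$ is $W$ times a function independent of $\lambda$. As $k\ge2$, the same holds for $\tilde c_1$. The terms of order $r^{n+2}$ now give
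\[
\im(\tilde c_2e^{2i\theta_j})+\frac{n}{2n+2}\,\theta_1'W'=w_jW,\qquad j=1,\dots,k,
\]
with $w_j$ independent of $\lambda$.

Suppose $k\ge3$, or $k=2$ with perpendicular sheets. Then there are real $a_j$ with $\sum a_j=1$ and $\sum a_je^{2i\theta_j}=0$. It follows that $\theta_1'W'=wW$ with $w$ independent of $\lambda$. If $\theta_1'\not\equiv0$, all $c(\cdot,\lambda)$ would be proportional on an interval. So the $\theta_j$ are constant, and $p$ splits.

In the remaining case $p=A\xi_1^2+2B\xi_1\xi_2+C\xi_2^2$, and its two zero lines form a constant angle $\vartheta\ne\pi/2$. Then $4(B^2-AC)=(A+C)^2\tan^2\vartheta$ is a square in $\R[s]$, and again $p$ splits.
\end{proof}

\subsection{Lines through farthest points}\label{sec:far}

Let $\Phi$ be a convex function. A \emph{direction of $\Phi$ at $x$} is a limit of gradients $\nabla\Phi(x_j)$ with $x_j\to x$. The $x_j$ may be taken outside any given null set. The convex hull of the directions is the subdifferential $\partial\Phi(x)$. If convex functions converge to $\Phi$, their subgradients at points tending to $x$ accumulate only in $\partial\Phi(x)$. We apply this to
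\[
R(x):=\max_{y\in K}|x-y| .
\]
Its directions at $x$ are the unit vectors $(x-y)/R(x)$ with $y\in K$ farthest from $x$.

We need three published facts. Here $\mathrm{WF}_A$ is the analytic wave front set.
\begin{enumerate}
\item[(M1)] (Mirror points \cite{AQ96,LQ}; see \cite[Section 7]{Agr}.) Let $z$ lie on a real-analytic surface contained in $N(f)$. Let $y\ne z$ be a nearest or a farthest point of $K$ from $z$. Then the reflection of $y$ in the tangent plane at $z$ belongs to $K$.
\item[(M2)] (\cite[Theorem 8.5.6]{Hor}.) If $K$ lies in a closed ball whose boundary has normal $u$ at $y\in K$, then $(y,\pm u)\in\mathrm{WF}_A(f)$.
\item[(M3)] (FBI transforms \cite[Chapter 7]{Sjo}, \cite[Section 2.6]{HS}.) Let $\varphi(\alpha,y)$ be a quadratic polynomial in $y$, holomorphic in $\alpha$ near $\alpha_0\in\C^3$. Suppose that at $(\alpha_0,y_0)$, with $y_0$ real, $\partial_y\varphi$ is real and nonzero, $\im\partial_y^2\varphi>0$, and $\det\partial_\alpha\partial_y\varphi\ne0$. If $\int e^{i\varphi(\alpha,y)/h}f(y)\,\rmd y=0$ for all $\alpha$ near $\alpha_0$ and all $h>0$, then $(y_0,-\partial_y\varphi(\alpha_0,y_0))\notin\mathrm{WF}_A(f)$.
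\end{enumerate}
The usual cutoff near $y_0$ is omitted in (M3), since for such phases it changes the integral by an exponentially negligible term.

\begin{proposition}[Real roots]\label{prop:roots}
For every $x\in\R^3$ and every direction $u$ of $R$ at $x$,
\begin{equation}\label{eq:roots}
P(x+tu)=P_d(u)\prod_{j=1}^d(t+r_j)\qquad\text{with }0\le r_j\le R(x).
\end{equation}
\end{proposition}

\begin{proof}
The assertion passes to limits, so it suffices to treat almost every $x$. By Alexandrov's theorem, $u=\nabla R$ has a symmetric differential $\Lambda$ almost everywhere. We have $\Lambda u=0$. We also have $\Lambda\ge1/R(x)$ on $u^\perp$, because $R\ge|\cdot-y|$ with equality at $x$, where $y$ is the farthest point. So $\Lambda$ has rank two, and $I+t\Lambda$ is invertible for $t\in\C\setminus[-R(x),0]$. By the density theorem, $u$ cannot map a set of positive measure into a curve. Thus $P_d(u)\ne0$ almost everywhere.

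Next we show that, for almost every $x$, all roots outside $[-R(x),0]$ are simple. Otherwise there is a set of positive measure on which such a multiple root $t(x)$ has constant multiplicity. Being a simple root of a derivative, it is an analytic function of $(x,u(x))$ on a smaller set of positive measure. Put $z(x)=x+t(x)u(x)$. Let $X\subset S_\C$ be an irreducible variety of least dimension that contains $z(x)$ for a set of $x$ of positive measure. At almost every point of this set, $z(x)$ is a smooth point of $X$, and differentiation gives $(I+t\Lambda)\R^3\subset T_zX+\C u$. Hence $X$ is a component of $S_\C$ transversal to $u$. By minimality, $z(x)$ is almost never singular on $S_\C$. So $u\cdot\nabla P(z)\ne0$, a contradiction.

It remains to exclude a simple root $t\notin[-R(x),0]$. Let $y_0=x-R(x)u\in K$ and $z_0=x+tu$. If $t>0$, then $y_0$ is the unique farthest point of $K$ from $z_0$. If $t<-R(x)$, it is the unique nearest point. In both cases $y_0$ is not in the tangent plane of $S$ at $z_0$, contrary to (M1).

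If $t$ is not real, choose $\sigma_0=\pm1/(R(x)+t)$ with $\im\sigma_0>0$. Consider $\varphi=\sigma(y-z)^2/2$ with the parameter $\alpha=(z,\sigma)\in S_\C\times\C$ near $(z_0,\sigma_0)$. At the base point, $\partial_y\varphi=\mp u$ and $\partial_y^2\varphi=\sigma_0I$. The $\alpha$-derivatives of $\partial_y\varphi$ span $T_{z_0}S_\C+\C u=\C^3$. Now \eqref{eq:gauss} and (M3) contradict (M2).
\end{proof}

Call a polynomial $q\ne0$ \emph{adapted} to a convex function $\Phi$ if, for every $x$ and every direction $v$ of $\Phi$ at $x$, the polynomial $t\mapsto q(x+tv)$ is zero or has only real nonpositive roots. By Hurwitz's theorem it suffices to check this for almost every $x$. Adaptedness therefore passes to factors of $q$, and to nonzero limits of simultaneous rescalings of $q$ and $\Phi$. In particular, the tangent cone of $q$ at $x$ is adapted to the support function of $\partial\Phi(x)$. Proposition~\ref{prop:roots} implies that $P$ is adapted to $R$.

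\subsection{Positivity at the circumcentre}\label{sec:pos}

\emph{From now on we assume $m<d$ and seek a contradiction.} Let $R_0=R(0)$, and let $E\subset S^2$ be the compact set of directions of $R$ at $0$. Since $0$ minimizes $R$,
\begin{equation}\label{eq:conv}
0\in\conv E .
\end{equation}
The form $P_m$ is adapted to the support function of $E$. Moreover, if $x_j\to0$ and $x_j/|x_j|\to e$, then the directions of $R$ at $x_j$ accumulate only at points of $E$ nearest to $e$.

\begin{lemma}\label{lem:order}
For $u\in E$, the polynomials $P$ and $P_m$ have the same order along $\R u$.
\end{lemma}

\begin{proof}
Call the orders $k$ and $k'$. Clearly $k\le k'$, so let $k'\ge1$. Consider a thin cone $\mathcal C=\{su+\xi:0<s<s_0,\ |\xi|\le\delta s\}$. By (D2), for small $\delta$ and $s_0$, the set $S$ cuts the boundary of each cross-section into $2k'$ arcs on which $P$ has alternating signs. By Hardt's triviality theorem \cite[Section 9.3]{BCR}, we may also assume that $\mathcal C$, together with $S$, its axis and its lateral boundary, is a product over $(0,s_0)$.

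Take the component of $\mathcal C\setminus S$ that contains one of the arcs. It contains points $x$ with $|x|$ and $|x/|x|-u|$ arbitrarily small, taken from the corresponding sector of $P_m$. A direction of $R$ at such an $x$ is close to $u$. By \eqref{eq:roots}, the ray from $x$ in that direction misses $S$. So the closure of the component contains the axis.

Thus, in each cross-section, the component of every arc has the centre in its closure. In particular the centre lies in $S$. Two arcs cannot lie in the same component: a path joining them would miss the centre and separate two arcs of the opposite sign. Hence at least $2k'$ components meet at the centre. For generic $s$ the centre has multiplicity $k$ in the cross-section, so at most $2k$ components meet there.
\end{proof}

Let $b=B/Q$ be a quotient of real forms with $\deg B=\deg Q+1$, and let $u\in S^2$. Assume that the leading form of $Q$ along $\R u$ has only real linear factors. We call $b$ \emph{finite at $u$} if the order of $B$ along $\R u$ is at least that of $Q$. In this case we put
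\[
b[u]:=\re\lim_{r\to0}b(u+r\zeta),\qquad\text{where }0\ne\zeta\in\C^3,\ \zeta\cdot u=\zeta^2=0 .
\]
This does not depend on $\zeta$. It is linear in $b$, odd in $u$, and compatible with orthogonal maps. It equals $b(u)$ where $b$ is regular.

\begin{proposition}[Positivity]\label{prop:pos}
The function $b=P_{m+1}/P_m$ is finite at every $u\in E$, and $b[u]>0$. Consequently $E\cap(-E)=\emptyset$.
\end{proposition}

\begin{proof}
Write the leading form of $P$ along $\R u$ as in Lemma~\ref{lem:split}. It also equals $\sum_{j=m}^ds^{j-k}p_j(\xi)$, where $p_j$ comes from $P_j$. By Lemma~\ref{lem:order}, $p_m\ne0$. So $b$ is finite at $u$, and $\beta=s^{m-k}\beta_0$ with $\beta_0(0)\ne0$. Since $|\alpha_i\cdot\zeta|$ is a constant multiple of $|\alpha_i|$,
\begin{equation}\label{eq:bu}
b[u]=\re\frac{p_{m+1}(\zeta)}{p_m(\zeta)}=(\log|\beta_0|)'(0)+\sum_{i=1}^k(\log|\alpha_i|)'(0).
\end{equation}

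Fix $s>0$ with $\beta(s)\ne0$, and put $L=R_0+s$. We have $|x+R_0u|\le R(x)\le|x|+R_0$. Hence, along a sequence $r\to0$, the convex functions $r^{-2}(R(su+r\xi)-L)$ converge to a convex function $\Phi$ on $u^\perp$ with $\Phi(0)=0$ and $\Phi(\xi)\ge|\xi|^2/(2L)$. If $v=\nabla\Phi(\xi)$ exists, the directions of $R$ at $su+r\xi$ are $u+rv+o(r)$. Dividing \eqref{eq:roots} by $r^k$ and passing to the limit gives
\[
\beta(s+t)\prod_{i=1}^k\alpha_i(s+t)\cdot(\xi+tv)=c\prod_{j=1}^d(t+r_j),\qquad0\le r_j\le L .
\]
Here $c\ne0$ for almost every $\xi$. Put $e_i=\deg\alpha_i$. Since $p$ has degree at most $d-k$ in $s$, the $i$-th factor has degree exactly $e_i+1$ in $t$, and
\begin{equation}\label{eq:deg}
\deg\beta_0+\sum e_i=d-m .
\end{equation}
As $s$ can be arbitrarily small, the roots of $\beta_0$ lie in $[-R_0,0)$. So the first term of \eqref{eq:bu} is at least $(\deg\beta_0)/R_0$.

Now let $\alpha=\alpha_i$ have degree $e\ge1$. On the line $\alpha(s)\cdot\xi=0$, choose $\xi\ne0$ at which the restriction of $\Phi$ is differentiable. Approaching $\xi$ from the two sides of the line, we obtain directions $v_\pm$ of $\Phi$ at $\xi$ with
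\[
\alpha(s+t)\cdot(\xi+tv_\pm)=\pm t\,q_\pm(t),\qquad q_\pm(t)=c_\pm\prod_{j=1}^e(t+r_j^\pm),
\]
where $c_\pm\ge0$ and $0\le r_j^\pm\le L$. In particular $q_\pm'(0)\ge e\,q_\pm(0)/L$. By the choice of $\xi$, we have $v_+-v_-=\tau\alpha(s)$ for a real $\tau$. Therefore
\[
\tau\,\alpha(s)\cdot\alpha(s+t)=q_+(t)+q_-(t),
\]
and $\tau\ge0$. If $\tau>0$, this gives $(\log|\alpha|)'(s)\ge e/L$.

If $\tau=0$, then $q_\pm=0$, so $\alpha(s+t)\perp\xi+tv_+$ for all $t$. As $\alpha$ is nonconstant with coprime components, $e=1$ and $|\alpha(s+t)|$ is a constant multiple of $|\xi+tv_+|$. By convexity,
\[
(\log|\alpha|)'(s)=\xi\cdot v_+/|\xi|^2\ge\Phi(\xi)/|\xi|^2\ge1/(2L).
\]
Letting $s\to0$ in both cases, we get $b[u]\ge(d-m)/(2R_0)$ from \eqref{eq:bu} and \eqref{eq:deg}. The last assertion follows from $b[-u]=-b[u]$.
\end{proof}

\subsection{Nearest points on the sphere}\label{sec:sphere}

Put $Z=E\cup(-E)$. Let $\varrho_\pm$ be the spherical distance to $\pm E$, and put
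\[
\varrho=\min(\varrho_+,\varrho_-),\qquad g=\varrho_+-\varrho_-,\qquad Y=g^{-1}(0).
\]
Then $g$ is odd and $Y\cap Z=\emptyset$. By \eqref{eq:conv}, $\varrho_\pm\le\pi/2$.

We call a nonconstant real form $Q$ \emph{admissible} if
\begin{itemize}
\item it is square-free and has no linear factor,
\item it is adapted to the support function of $E$,
\item all complex branches of the curve $Q=0$ at real points are real and smooth.
\end{itemize}
Every factor of $P_m$ is adapted, and so has real zeros. By (D2), $P_m$ is therefore square-free, and its nonlinear real irreducible factors are admissible.

Fix an admissible $Q$ with zero set $\Gamma\subset S^2$. The components of $S^2\setminus\Gamma$ are called \emph{chambers}. A great circle is \emph{full} if the restriction of $Q$ to its plane splits into real linear factors. A tangent direction is full if its great circle is. Fullness is a closed condition. Adaptedness gives:
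\begin{enumerate}
\item[(A)] A shortest arc from a point to $E$, or to $-E$, lies on a full circle and has no zero of $Q$ in its interior.
\end{enumerate}
Hence the closure of each chamber meets both $E$ and $-E$, and each chamber meets $Y$. For $x\notin Z$, let $A(x)$ be the set of initial directions of the shortest arcs from $x$ to $Z$.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item[(a)] Let $\phi$ be a local defining function of a branch of $\Gamma$ at $x\notin Z$. Then $\partial_\eta\log|\phi|(x')\to+\infty$ as $x'\to x$, where $x'\notin\Gamma$ and $\eta\in A(x')$.
\item[(b)] Let $I$ be a closed arc of full directions at $x\notin\Gamma$, possibly a single direction. Let $I_j\to I$ be arcs of directions at points $x_j\to x$, with full endpoints. Then $I_j$ consists of full directions for large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume that $\eta$ converges. The function $\phi$ does not vanish identically on the limit circle. So, on the circle through $x'$, a fixed positive number of its complex zeros tend to $x$. By (A) they are real and lie behind $x'$. Factoring them out proves the claim.

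(b) All but finitely many circles through $x$ meet $Q=0$ in simple points. If such a circle is full, so are all nearby circles. It is therefore enough to show that, near a fixed full circle through $x$, the full directions at $x_j$ form an interval.

Take a branch of $\Gamma$ at a zero on the fixed circle, with a real parameter $\tau$. The slope $c_j(\tau)$ of the circle joining $x_j$ to the branch is holomorphic in a small disc, and real for real $\tau$. For some $\nu$ and all large $j$, it takes each value near the fixed slope exactly $\nu$ times, and has $\nu-1$ critical points. A direction is full exactly when these $\nu$ preimages are real for every branch. Suppose this holds for two slopes $c<c'$. Rolle's theorem at both levels shows that the critical points are real and simple, with minima at most $c$ and maxima at least $c'$. So every value in $[c,c']$ has $\nu$ real preimages.
\end{proof}

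Let $x\notin\Gamma\cup Z$, and let $u_1,u_2$ be nearest points of $Z$, with directions $\eta_1,\eta_2\in A(x)$. We call $(x,u_1,u_2)$ \emph{narrow} if $\eta_1$ and $\eta_2$ point to the same side of some circle through $x$ that is not full. For $\eta_1\ne\eta_2$, this means that the shorter arc from $\eta_2$ to $-\eta_1$ contains a direction that is not full.

\begin{lemma}[Narrow triples]\label{lem:narrow}
Let $\Omega$ be a chamber. Let $\chi(x,u)$ be a continuous real function of the pairs for which $u$ is a point of $Z$ nearest to $x$ and the arc from $x$ to $u$ lies in $\overline\Omega$. Suppose $\chi(x,u_1)-\chi(x,u_2)$ is an integer for all narrow triples with $x\in\Omega$. Then it is zero for all of them.
\end{lemma}

\begin{proof}
Call a narrow triple \emph{bad} if the difference is nonzero, and suppose one exists. By uniform continuity, $\varrho(x)\ge\varrho_0>0$ for all bad triples. Choose $c>0$ so small that some bad triple has $|Q(x)|\ge c$, and that $\partial_\eta|Q|(x)>0$ whenever $|Q(x)|=c$, $\varrho(x)\ge\varrho_0$ and $\eta\in A(x)$. This is possible by Lemma~\ref{lem:local}(a). By Lemma~\ref{lem:local}(b), the bad triples with $|Q(x)|\ge c$ form a compact set. Take one that minimizes $\varrho(x)$.

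Let $J$ be the shorter arc from $\eta_1$ to $\eta_2$. For $\eta\in J$, let $x_\eta$ be the point at a small distance $\varepsilon$ from $x$ in direction $\eta$. Then $|Q(x_\eta)|\ge c$ and $\varrho(x_\eta)<\varrho(x)$. As $\varepsilon\to0$, the elements of $A(x_\eta)$ approach elements of $A(x)$ closest to $\eta$, and these lie in $J$. So all triples at $x_\eta$ are narrow, and by minimality none is bad.

Thus $\chi(x_\eta,u)$ does not depend on $u$, and is continuous in $\eta$. It stays within $o(1)$ of $\chi(x,u_1)+\mathbb Z$. At the ends of $J$ it is within $o(1)$ of $\chi(x,u_1)$ and of $\chi(x,u_2)$. These two values must be equal, a contradiction.
\end{proof}

Taking for $\chi$ the indicator of $u\in E$, we obtain:
\begin{enumerate}
\item[(B)] No narrow triple has $u_1\in E$ and $u_2\in-E$.
\end{enumerate}

\begin{lemma}\label{lem:Y}
We have $Y\cap\Gamma=\emptyset$. Moreover, for every linear factor $\ell$ of $P_m$, the circle $\ell=0$ is full.
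\end{lemma}

\begin{proof}
Suppose $x\in Y\cap\Gamma$. Project centrally to the tangent plane at $x$, and write a branch as
\[
\phi=t_2-\psi(t_1)=0,\qquad\psi(t_1)=ct_1^\nu+\dots,\qquad\nu\ge2,\quad c<0 .
\]
Apply (A) to points just above $x$. In the limit we get $\eta_\pm\in A(x)$ that lead to $\pm E$ and lie in the closed upper half-plane. The directional derivative of $g$ at $x$ is negative at $\eta_+$ and positive at $\eta_-$. Hence $Y$ contains points $x'=(t_1,t_2)\to0$ with $t_2>0$ and $t_1=O(t_2)$. We may assume $x'\notin\Gamma$; otherwise we start again from $x'$, where there is only one branch.

The line through $x'$ with slope $\psi'(t_1)$ meets the branch where $t_2+\psi'(t_1)\tau=\psi(t_1+\tau)$. With $\tau=t_2^{1/\nu}z$ this tends to $1=cz^\nu$, which has nonreal roots. So the line is not full. It is perpendicular to $\nabla\phi(x')$, so by Lemma~\ref{lem:local}(a) all of $A(x')$ points to one side of it. This contradicts (B).

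Since $g$ is odd, the circle $\ell=0$ contains a point $x\in Y$. As $\ell$ is adapted, there are shortest arcs from $x$ to $E$ and to $-E$ in the hemisphere $\ell\ge0$. If the circle were not full, neither arc could lie on it. This again contradicts (B).
\end{proof}

\subsection{Nonlinear factors}\label{sec:curved}

\begin{proposition}\label{prop:curved}
Let $Q$ be admissible of degree $n$. There is no real form $B$ of degree $n+1$ such that $b=B/Q$ is finite with $b[u]>0$ at every $u\in E$.
\end{proposition}

\begin{proof}
We first show that $\Gamma$ consists of $n$ nested curves, and then count zeros of $B$. Call a chamber \emph{hyperbolic} if all directions at one of its points are full. By G\aa rding's theorem \cite{Gar}, such a chamber is convex, and all directions at all of its points are full.

\medskip\noindent\emph{Step 1: A direction field on $Y$.}
Let $\Omega$ be a chamber that is not hyperbolic. By Lemma~\ref{lem:Y}, $Y\cap\Omega$ is compact. For $x$ in this set, let $A_\pm(x)\subset A(x)$ be the directions leading to $\pm E$. By (B), the set $A_+(x)\cup(-A_-(x))$ lies in one component $T(x)$ of the full directions at $x$. This is a closed arc of length less than $\pi$. Let $\alpha(x)$ be its counterclockwise endpoint. Under small changes of $x$, directions that are not full remain so, and full circles with simple zeros remain full. Together with Lemma~\ref{lem:local}(b), this shows that $\alpha$ is continuous.

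A partition of unity gives a smooth vector field near $Y\cap\Omega$ that makes an acute angle with all of $T(x)$. The function $g$ decreases strictly along it. Thus $Y\cap\Omega$ is a finite union of Jordan curves transversal to its flow. By the Poincar\'e--Hopf theorem,
\begin{equation}\label{eq:index}
\text{$\alpha$ has index one along each component of $Y$ that bounds a disc in $\Omega$.}
\end{equation}

\medskip\noindent\emph{Step 2: Simply connected chambers are hyperbolic.}
Suppose $\Omega$ is simply connected and not hyperbolic, and let $Y'$ be a component of $Y\cap\Omega$. To $x\in Y'$ assign the oriented open chord of $\Omega$ through $x$ in direction $\alpha(x)$. It depends continuously on $x$, because all zeros of $Q$ on its circle are real. This circle is tangent to a branch of $\Gamma$, since otherwise all nearby circles would be full. The chords thus form a compact connected subset of a semialgebraic curve, that is, a finite graph $\mathcal G$.

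Subdivide $\mathcal G$ so that, along each open edge, the circle has one ordinary tangency, at a pair $\pm z$, and simple zeros otherwise. Along the edge the circle turns infinitesimally about $\pm z$. These points are not on the open chord, so the whole chord moves to one side. Orient the edge so that the chord moves to its left. Each chord cuts $\Omega$ in two. The area of the right part is continuous on $\mathcal G$ and increases strictly along each edge. So $\mathcal G$ has no directed cycle.

For a chord on an open edge, a small counterclockwise turn about \emph{any} of its points destroys fullness. Indeed, this holds for the point $x\in Y'$, and turns about other points of the chord displace the circle at $z$ to the same side.

Suppose two edges both leave, or both enter, a vertex. Then there are points arbitrarily close to the midpoint of its chord that lie on a nearby chord of each edge. By Lemma~\ref{lem:local}(b), all directions between these two chords are full. This contradicts the preceding paragraph.

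Hence $\mathcal G$ is an arc or a point. Sliding $x$ to the midpoint of its chord, we see that the loop $(x,\alpha(x))$ is contractible in the unit tangent bundle of $\Omega$. This contradicts \eqref{eq:index}.

\medskip\noindent\emph{Step 3: The shape of $\Gamma$.}
The set $\Gamma$ is a nonempty finite graph with vertices of even degree. A minimal disc bounded by one of its cycles is therefore a chamber $\Omega_0$, and by Step 2 it is hyperbolic. Use polar coordinates about a point of $\Omega_0$. Each meridian meets $\Gamma$ at polar distances $\theta_1\le\dots\le\theta_n$. These depend continuously on the longitude and are generically distinct. If $\theta_j=\theta_{j+1}$ somewhere, the chambers between these two graphs are simply connected, and hence hyperbolic.

For $j=1$ this would give two convex chambers with a common boundary arc. That arc would be geodesic, and $Q$ would have a linear factor. So $\theta_1<\theta_2$, and $\partial\Omega_0$ is a smooth strictly convex curve that meets no other branch. Circles that narrowly miss $\overline\Omega_0$ are then not full. Every point outside $\pm\overline\Omega_0$ lies on such a circle, so only $\pm\Omega_0$ are hyperbolic. It follows that $\theta_1<\dots<\theta_n$.

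Thus $\Gamma$ consists of disjoint smooth nested curves $\gamma_1,\dots,\gamma_n$, separated by $n-1$ annular chambers, which we call \emph{bands}. The number $n$ is even. Otherwise the middle curve would be antipodally symmetric and would meet $Y$.

No component of $Y$ bounds a disc in a band. To see this, take at each point of the band the left tangent to $\gamma_1$, and turn it by a small fixed angle away from $\Omega_0$. This field is continuous on the band. On $Y$ it is not full, hence never parallel to $\alpha$. So $\alpha$ would have index zero, contrary to \eqref{eq:index}. Therefore $Y$ cuts each band into at least two nested annuli, on which $g$ has alternating signs.

\medskip\noindent\emph{Step 4: Every meridian arc crossing the closure of such an annulus $U$ meets $Z$.}
Suppose one does not. Then the longitude has a continuous real lift on $Z\cap\overline U$. Subtracting a continuous extension of this lift, we get a map $\vartheta$ of degree one from the closed band to $\R/\mathbb Z$ that vanishes on $Z\cap\overline U$.

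The set $Z\cap\overline U$ is open and closed in the part of $Z$ in the closed band. By Lemma~\ref{lem:narrow}, a narrow triple has both or neither of $u_1,u_2$ in it. Let $\chi(x,u)$ be the increment of $\vartheta$ along the arc from $u$ to $x$ if $u\in\overline U$, and zero otherwise. Then Lemma~\ref{lem:narrow} applies to $\chi$.

Say $g<0$ on $U$, and let $Y'\subset Y$ be a boundary curve of $U$. For $x\in Y'$, the nearest points $u\in E$ lie in $\overline U$. Their directions lie in $T(x)$, so any two of them form a narrow triple with $x$. Hence $\chi(x,u)$ does not depend on $u$, and is a continuous real lift of $\vartheta$ on $Y'$. This is impossible, since $\vartheta$ has degree one.

\medskip\noindent\emph{Step 5: Counting zeros.}
Assume that $B$ exists. At a point of $Z$ where $b$ is not regular, its reduced numerator and denominator both vanish. There are finitely many such points. Take a great circle through $\Omega_0$ that avoids them, place the pole on it, and follow one of its two meridians.

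Step 4 gives successive points of $Z$ on this meridian, one for each annulus, which we call \emph{marks}. At a mark, $b$ has the sign of $-g$. In each band the marks take both signs, so $B$ vanishes strictly between the first and the last one.

For $2\le j\le n-1$, the last mark of the band before $\gamma_j$ and the first mark of the band after it have the same sign. Then $B$ vanishes on the closed arc between them, for otherwise $b$ would change sign there exactly once, at a simple pole. This gives $2n-3$ distinct zeros of $B$.

At a point $u\in Z\cap\gamma_1$, the number $b[u]$ is the limit of $b$ along the normal to $\gamma_1$. Therefore
\begin{equation}\label{eq:cap}
(\pm E)\cap\overline\Omega_0\ \text{ lies in the closure of }\ \{x\in\Omega_0:\pm b(x)>0\}.
\end{equation}
In particular $b$ takes both signs in $\Omega_0$, and we can choose the circle so that $B$ has a further zero there. No two of these $2n-2$ zeros are antipodal. Hence $2n-2\le n+1$. As $n$ is even, $n=2$.

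\medskip\noindent\emph{Step 6: The case $n=2$.}
If $Q$ divides $B$, then $b$ is linear and positive on $E$, contrary to \eqref{eq:conv}. So $b$ is nowhere regular on $\Gamma$, and the marks lie in the open band. We may assume $Q>0$ on $\pm\Omega_0$. After exchanging $\Omega_0$ and $-\Omega_0$ if necessary, $g>0$ on $\gamma_1$.

On each circle as in Step 5, the first mark and the antipode of the last mark lie in $-E$. So $B=bQ>0$ at both. They bound an arc through $\Omega_0$ of length less than $\pi$. The cubic $B$ cannot have the signs $+,-,+,-,+$ along this arc. It follows that the closure $C$ of $\{x\in\Omega_0:B(x)<0\}$ is convex. By \eqref{eq:cap} and (A), every point of $\overline\Omega_0$ has a nearest point of $-E$ in $C$.

Take $u\in E\cap\overline\Omega_0$. Since $g(u)<0$, we have $u\in\Omega_0$ and $B(u)>0$. So $\pm u\notin C$. By separation, there is a unit vector $w\perp u$ with $w\cdot q<0$ for all $q\in C$. Every $x$ on the quarter circle from $u$ to $w$ is closer to $u$ than to $C$. Hence $g(x)<0$ as long as $x\in\overline\Omega_0$, and the quarter circle never reaches $\gamma_1$. So $w\in\Omega_0$ and $\varrho_-(w)>\pi/2$. This contradicts \eqref{eq:conv}.
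\end{proof}

\subsection{Linear factors}\label{sec:linear}

We show that each linear factor of $P_m$ is tangent to a smooth sheet of $S$. The first step is to see that crossings of $P_m=0$ continue as crossings of $S$.

\begin{lemma}[Crossings persist]\label{lem:edge}
Let $P_m$ have order $k\ge2$ along $\R e$, where $e\in S^2$, and put $F(s,\xi)=s^{-m}P(s(e+\xi))$ for $\xi\perp e$. There is an analytic curve $\xi(s)$ with $\xi(0)=0$ such that $F(s,\cdot)$ vanishes to order $k$ at $\xi(s)$ for all small $s$.
\end{lemma}

\begin{proof}
Since $E\cap(-E)=\emptyset$, we may assume $e\notin E$. The lowest term $p$ of $F(0,\cdot)$ is a product of $k$ distinct real linear forms, so $\partial_1p$ and $\partial_2p$ are independent. Let $F_j(s)$ denote the Taylor term of degree $j$ of $F(s,\cdot)$ at $\xi(s)$. By the implicit function theorem, we can choose $\xi(s)$ so that $F_{k-1}(s)$ lies in a fixed complement of the span of $\partial_1p,\partial_2p$.

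Suppose that some $F_j$ with $j<k$ is not identically zero. Put
\[
\nu=\min_{j<k}\frac{\operatorname{ord}_{s=0}F_j}{k-j}>0,\qquad z_s=s(e+\xi(s)).
\]
Write $w'$ for the projection of $w\in\R^3$ to $e^\perp$. As $s\to0^+$,
\[
s^{-m-k\nu}P(z_s+s^{1+\nu}w)\to q(w'),
\]
where $q$ is $p$ plus nonzero terms of lower degree. By our normalization, $q$ is not a translate of $p$. Thus \emph{$q$ has no zero of multiplicity $k$}.

Along a subsequence, $s^{-1-\nu}(R(z_s+s^{1+\nu}w)-R(z_s))$ converges to a convex function whose gradients are points of $E$ nearest to $e$. It therefore equals $\cos\varrho_+(e)\,(e\cdot w)+\sin\varrho_+(e)\,\Phi(w')$, where $\Phi$ is convex and $|\nabla\Phi|=1$. The polynomial $q$ is adapted to $\Phi$. By (D1) and (D2), its tangent cones are products of distinct real linear forms.

Let first $k=2$. Up to a factor, $q=\ell_1\ell_2-1$. Let $v$ be a direction of $\Phi$ at $0$. Adaptedness forces $\ell_1(v)\ell_2(v)=0$, say $\ell_2(v)=0<\ell_1(v)$. Since $\Phi$ is $1$-Lipschitz, $\nabla\Phi(v)=v$. Choose $w\perp v$ with $\ell_2(w)>0$. A direction $v'$ at $v+\varepsilon w$ is close to $v$, and $v'\cdot w\ge0$ by convexity. Along the ray from $v+\varepsilon w$ in direction $v'$, the polynomial $q$ starts negative and tends to $+\infty$. This contradicts adaptedness.

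Now let $k\ge3$. If a product of linear forms is adapted to a convex function, then each of its closed sectors contains a gradient of that function, because a ray from an interior point cannot leave the sector. We use this twice.

First, $p$ is adapted to $\Phi_\infty=\lim_{t\to\infty}\Phi(t\,\cdot)/t$, whose gradients are unit vectors. Every open half-plane contains a closed sector of $p$ minus its vertex. So $\Phi_\infty>0$ off the origin, and $\Phi$ tends to infinity at infinity. Second, at a singular point of $q=0$, every closed half-plane contains a closed sector of the tangent cone. So $0\in\partial\Phi$ there, and the point minimizes $\Phi$.

Next consider a smooth point $x$ of $q=0$ at which the restriction of $\Phi$ to the curve has a local minimum. Let $\tau$ be a unit tangent, and let $h$ be the support function of $\partial\Phi(x)$. Then $h(\pm\tau)\ge0$. The linear tangent cone is adapted to $h$, so $h$ has directions at $\tau$ on both closed sides of the tangent line. Hence $h(\tau)\tau\in\partial\Phi(x)$, and likewise $-h(-\tau)\tau\in\partial\Phi(x)$. So $x$ minimizes $\Phi$ as well. It follows that every component of $q=0$ contains a minimizer of $\Phi$.

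The minimizer is unique. Otherwise there is a segment of minimizers, at whose interior points both unit normals are directions of $\Phi$. Adaptedness then gives $q=t_2^jq_0(t_1)$ in coordinates in which the segment lies on $t_2=0$. This is impossible, as $p$ has at least three distinct factors.

So the curve $q=0$ is connected, and smooth except possibly at the minimizer. It has $2k$ ends, and each of them must run into that point. The multiplicity there is at least $k$, a contradiction.
\end{proof}

\begin{proposition}[Symmetry]\label{prop:sym}
If $\ell$ is a linear factor of $P_m$, then $E$ is invariant under reflection in the plane $\ell=0$.
\end{proposition}

\begin{proof}
Let $\ell=x_3$. We describe $S_\C$ near each complex direction $e$ in the plane $x_3=0$, using a chart $x=s(e+\xi)$ and the equation $F=s^{-m}P=0$.

If $P_m/\ell$ does not vanish at $e$, the implicit function theorem gives a unique smooth sheet, which meets $s=0$ transversally along $x_3=0$. If $P_m/\ell$ vanishes at $e$, then $e$ is a real direction by Lemma~\ref{lem:Y}. By Lemma~\ref{lem:edge}, $F(s,\xi(s)+\eta)$ has order $k$ in $\eta$, with $k$ distinct tangents, for all small complex $s$. Substitute $\eta=(t,t\tau)$ in generic linear coordinates, divide by $t^k$, and solve for $\tau$. This splits $F=0$ into $k$ smooth sheets transversal to $s=0$. Exactly one of them meets $s=0$ along $x_3=0$.

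These local sheets agree on overlaps. By compactness they form a holomorphic graph $x_3=\psi(x_1,x_2)$ over a punctured neighbourhood of $0\in\C^2$, with $\psi=O(|x_1|^2+|x_2|^2)$. By Hartogs's theorem $\psi$ extends across $0$, and by uniqueness it is real on $\R^2$. So $S$ contains a real-analytic surface through $0$ with tangent plane $x_3=0$. Now apply (M1) to the farthest points $-R_0u$, $u\in E$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cone} (the cone theorem)}\label{sec:end}

Let $G$ be the group generated by the reflections of Proposition~\ref{prop:sym}; it is trivial if $P_m$ has no linear factor. A nonzero harmonic multiple of $P_m$ is odd under each generator, and so vanishes on all $G$-images of the mirror planes. There are therefore finitely many such images, and $G$ is finite. Put
\[
\bar b=\sum_{\sigma\in G}\frac{P_{m+1}}{P_m}\circ\sigma .
\]
By Propositions~\ref{prop:pos} and \ref{prop:sym}, $\bar b$ is finite with $\bar b[u]>0$ at every $u\in E$.

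Since $P_m$ is square-free, $\bar b$ has at most simple poles, along $G$-images of the factors of $P_m$. A function invariant under a reflection cannot have a simple pole along its mirror. Hence $\bar b=B/Q$, where $Q$ is the product of the distinct $G$-images of the nonlinear irreducible factors of $P_m$, and $\deg B=\deg Q+1$.

If there are no such factors, then $\bar b$ is linear and positive on $E$, contrary to \eqref{eq:conv}. Otherwise $Q$ is admissible, because $E$ is $G$-invariant, and this contradicts Proposition~\ref{prop:curved}. So the assumption $m<d$ is false, and Theorem~\ref{thm:cone} is proved.

\section{Discussion}\label{sec:disc}

We have shown that a surface in $\R^3$ on which the spherical means of a nonzero compactly supported function vanish lies in a single harmonic cone, with vertex at the circumcentre of the support. Compared with \cite{Agr}, no ruling is assumed, and the question raised there of whether the vertices coincide is answered affirmatively. For photoacoustic tomography with constant sound speed, this settles uniqueness for detector surfaces of any size and position, when data are available for all times. It gives no stability estimate. By the Hahn--Banach theorem, it also answers the question of Lin and Pinkus for surfaces: the continuous radial functions centred on a surface span a dense subspace of $C(\R^3)$ exactly when the surface lies in no harmonic cone.

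Two questions remain. First, we do not determine which curves $V$ can occur together with a given nonplanar cone. This converse problem was raised in \cite{AQ01}, and depends on how many harmonic polynomials the cone divides. Second, we do not prove the conjecture in dimensions above three. Proposition~\ref{prop:roots} holds in every dimension with the same proof. The later steps use that a line has codimension two and that the tangent cone meets the unit sphere in a curve. Proposition~\ref{prop:curved} in particular would need a replacement.

\begin{thebibliography}{99}
\bibitem{Agr} M.~Agranovsky. Ruled nodal surfaces of Laplace eigenfunctions and injectivity sets for the spherical mean Radon transform in $\R^3$. arXiv:1504.01250, 2015.
\bibitem{ABK} M.~Agranovsky, C.~Berenstein and P.~Kuchment. Approximation by spherical waves in $L^p$-spaces. \emph{J. Geom. Anal.} 6 (1996), 365--383.
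\bibitem{AQ96} M.~Agranovsky and E.~T.~Quinto. Injectivity sets for the Radon transform over circles and complete systems of radial functions. \emph{J. Funct. Anal.} 139 (1996), 383--414.
\bibitem{AQ01} M.~Agranovsky and E.~T.~Quinto. Geometry of stationary sets for the wave equation in $\R^n$: the case of finitely supported initial data. \emph{Duke Math. J.} 107 (2001), 57--84. Announcement: arXiv:math/9911160.
\bibitem{AVZ} M.~Agranovsky, V.~V.~Volchkov and L.~Zalcman. Conical uniqueness sets for the spherical Radon transform. \emph{Bull. London Math. Soc.} 31 (1999), 231--236.
\bibitem{AK} G.~Ambartsoumian and P.~Kuchment. On the injectivity of the circular Radon transform. \emph{Inverse Problems} 21 (2005), 473--485.
\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy. \emph{Real Algebraic Geometry}. Springer, 1998.
\bibitem{Gar} L.~G\aa rding. An inequality for hyperbolic polynomials. \emph{J. Math. Mech.} 8 (1959), 957--965.
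\bibitem{Hal} M.~Haltmeier. Exact reconstruction formulas for a Radon transform over cones. \emph{Inverse Problems} 30 (2014), 035001.
\bibitem{HS} M.~Hitrik and J.~Sj\"ostrand. Two minicourses on analytic microlocal analysis. arXiv:1508.00649, 2015.
\bibitem{Hor} L.~H\"ormander. \emph{The Analysis of Linear Partial Differential Operators I}. Springer, 1983.
\bibitem{KK} P.~Kuchment and L.~Kunyansky. Mathematics of thermoacoustic tomography. \emph{European J. Appl. Math.} 19 (2008), 191--224.
\bibitem{LQ} A.~K.~Louis and E.~T.~Quinto. Local tomographic methods in sonar. In \emph{Surveys on Solution Methods for Inverse Problems}, Springer, 2000, 147--154.
\bibitem{Sjo} J.~Sj\"ostrand. Singularit\'es analytiques microlocales. \emph{Ast\'erisque} 95 (1982).
\end{thebibliography}

\end{document}
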